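\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\Cech}{\v{C}ech}
\newcommand{\idf}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Approximating Persistent Homology in Euclidean Space in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In fixed dimension, the \Cech{} and Vietoris--Rips filtrations of $n$ points have $(1+\epsilon)$-approximations of linear size. However, the known ways of extracting a persistence diagram from these approximations take at least quadratic time in the worst case, unless the dimension is small.

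In this paper we show that the quadratic barrier can be broken in every fixed dimension. A randomized algorithm computes a multiplicative $(1+\epsilon)$-approximation of the persistence diagram of any $n$ points in $\R^d$ in time $O(n^{2-1/(25d^2)})$, regardless of the spread of the points and the number of features. For the Vietoris--Rips filtration the same holds in metric spaces of doubling dimension $d$. The main ingredient is a subquadratic algorithm for the rank of a sparse matrix with polynomially small separators.

Finally, we show that the exponent must tend to $2$ as $d$ grows, unless all sparse matrices are easy: for $d\geq3$, an exponent below $2-2/d$, for any constant approximation factor, would give a truly subquadratic algorithm for the rank of an arbitrary sparse matrix over $\Z_2$.
\end{abstract}

\section{Introduction}
Persistent homology describes the shape of a point cloud at all scales at once, and it has become a standard tool in data analysis. Computing it takes two steps. First one builds a sequence of simplicial complexes, usually the \Cech{} or Vietoris--Rips filtration. Then one extracts the persistence diagram by linear algebra.

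In fixed dimension the first step is well understood. Sheehy~\cite{Sheehy}, Dey \textit{et al.}~\cite{DFW}, Kerber and Sharathkumar~\cite{KS}, and Botnan and Spreemann~\cite{BS} showed that complexes of linear size suffice if birth and death times may be off by a factor $1+\epsilon$. The second step is where the time goes. The general algorithm takes matrix multiplication time~\cite{MMS}. Even a single Betti number of a general complex is as hard to compute as the rank of a sparse matrix~\cite{EP}, and as far as we know Wiedemann's quadratic bound for that problem~\cite{Wiedemann} has not been improved by a polynomial factor since 1986.

As an example, consider $n$ points sampled from a porous body in $\R^{20}$. An approximating complex can be cut in two by removing about $n^{19/20}$ simplices, but dense elimination on a cut of that size already costs more than $n^2$ with the best known matrix multiplication. An iterative method does not see the cuts at all, and costs $n^2$. We show that the two methods can be combined so that their combination is faster than either. One eliminates only inside small cells, and then iterates on very many vectors at the same time.

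\subsection{Contributions}
Fix a dimension $d\geq 2$, an accuracy $\epsilon>0$, a homological degree and a finite coefficient field. Our main result, Theorem~\ref{thm:main}, is a randomized algorithm which computes a $(1+\epsilon)$-approximation of the \Cech{} or Vietoris--Rips persistence diagram of $n$ points in $\R^d$ in time
\begin{equation*}
O\bigl(n^{2-1/(25d^2)}\bigr).
\end{equation*}
The approximation is multiplicative, so it is accurate at every scale, and nothing is assumed about the points. In the Vietoris--Rips case, $\R^d$ may be replaced by any metric space of doubling dimension $d$. We know of no earlier algorithm for this problem which is truly subquadratic in every fixed dimension.

The same theorem gives the bound $O(n^{w(1-1/d)})$ for every $w$ larger than the matrix multiplication exponent $\omega$. This is better for small $d$. With the recent bound $\omega\leq 9/4$~\cite{OpenAI,ABZ} the exponent in $\R^3$ is arbitrarily close to $3/2$, but the resulting bound is subquadratic only for $d\leq 8$.

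Behind the first bound is a result in linear algebra, Theorem~\ref{thm:rank}. If a sparse matrix can be recursively split along separators of size $O(m^{\beta})$, for \emph{any} fixed $\beta<1$, then its rank over a finite field can be computed in truly subquadratic time. This also applies, for instance, to the exact Betti numbers of $d$-dimensional images.

In the other direction, Theorem~\ref{thm:hard} shows that for $d\geq 3$ no constant factor approximation runs in time $O(n^\theta)$ with $\theta<2-2/d$, unless the rank of every sparse matrix over $\Z_2$ can be computed in truly subquadratic time. If the latter is impossible, then the best exponent lies between $2-2/d$ and $2-1/(25d^2)$. We do not close this gap. Our results are asymptotic: the constants grow rapidly with $d$ and $1/\epsilon$, and we have not implemented the algorithm.

\subsection{Outline}
Section~\ref{sec:back} fixes notation and states the known results that we use. Section~\ref{sec:rank} is purely algebraic and contains the rank algorithm. In Section~\ref{sec:approx} we reduce the approximation of persistence diagrams to ranks of matrices with small separators, and prove the main theorem. The conditional lower bound is proved in Section~\ref{sec:hard}.

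\subsection{Related work}
The complexes in Section~\ref{sec:tower} are built on nets and joined by simplicial maps, following Dey \textit{et al.}~\cite{DFW} and Botnan and Spreemann~\cite{BS}. Later constructions such as~\cite{CKR} improve the dependence of the size on $\epsilon$. Chen and Kerber~\cite{CK} compute persistence diagrams from ranks, and Kerber \textit{et al.}~\cite{KSS} speed up these rank computations by nested dissection. Both running times carry a factor for the number of persistent features, which can be linear in $n$. Our second bound is in the spirit of~\cite{KSS}, but has no such factor.

Kolbe and Mayr~\cite{KM} record $O(n^\omega)$ as the state of the art for multiplicative approximation in doubling spaces, and ask whether meaningful approximations exist in subquadratic time. They give a linear time algorithm for additive error and bounded diameter, a guarantee which says nothing about features at small scales. They also extend the reduction of Edelsbrunner and Parsa~\cite{EP}, and reduce matrix rank to multiplicative approximation by sampling an embedded complex. Section~\ref{sec:hard} follows this plan inside a fixed $\R^d$, with a graph layout of Kolmogorov--Barzdin type; see~\cite{GG}.

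Nested dissection with separators of size $m^\beta$ costs $m^{\omega\beta}$~\cite{LRT,AY}. The iterative method we use is Coppersmith's block version~\cite{Coppersmith} of Wiedemann's algorithm, with the sparse projections of Eberly \textit{et al.}~\cite{EGGSV}. Block Krylov methods have been combined with rectangular matrix multiplication to invert general sparse matrices in superquadratic time~\cite{CaK}. Over the reals, partial elimination followed by iteration is a familiar strategy; see for example~\cite{KPSZ}. Its analysis rests on condition numbers, which are not available over a finite field.

\section{Background material}\label{sec:back}
Throughout the paper we fix an integer $d\geq2$, a number $0<\epsilon\leq 1$, a degree $p\geq0$ and a finite field $\F$. Homology has coefficients in $\F$. A metric space $M$ has \idf{dimension at most $d$} if there is a constant $C_0$ such that, whenever $R\geq\rho>0$, a closed ball of radius $R$ contains at most $C_0(R/\rho)^d$ points with pairwise distances at least $\rho$. This holds for $\R^d$ and for every space of doubling dimension $d$. We fix such a space $M$.

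Implicit constants may depend on $d,\epsilon,p,\F$ and $C_0$, and $\Ot$ also hides powers of the logarithm of the input size. For the geometric steps we assume, as in~\cite{HM}, that distances, arithmetic, logarithms and integer parts take constant time. The linear algebra uses only words of logarithmic length.

\subsection{Persistence modules and approximations}
Two persistence modules $\mathbb U$ and $\mathbb V$ over $(0,\infty)$ are \idf{$c$-approximate} if there are maps $U(\alpha)\to V(c\alpha)$ and $V(\alpha)\to U(c\alpha)$ which commute with the structure maps, and whose compositions in either order are structure maps. Their persistence diagrams are then within bottleneck distance $\log c$ on the logarithmic scale~\cite{CCGGO}. By a \idf{$c$-approximation} of the diagram of $\mathbb U$ we mean the list of intervals of such a module $\mathbb V$.

Let $Q\subseteq M$ be finite. The simplices of the Vietoris--Rips complex at scale $\alpha$ are the subsets of $Q$ of diameter less than $2\alpha$. If $M=\R^d$, the simplices of the \Cech{} complex are the subsets contained in an open ball of radius $\alpha$. We fix one of the two constructions and denote it by $K(Q;\alpha)$. Write $(Q,\alpha)\preceq(Q',\alpha')$ if $\alpha\leq\alpha'$ and some map $F\colon Q\to Q'$ moves every point by at most $\alpha'-\alpha$. The next lemma is standard.

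\begin{lemma}\label{lem:functor}
Every such $F$ is a simplicial map $K(Q;\alpha)\to K(Q';\alpha')$, and the induced map on homology does not depend on $F$. Every diagram formed from these induced maps commutes.
\end{lemma}
\begin{proof}
Let $F$ and $F'$ be two such maps and $\sigma$ a simplex. By the triangle inequality $F(\sigma)\cup F'(\sigma)$ is a simplex, so the maps are simplicial and contiguous. Identities and compositions are again maps of the same kind.
\end{proof}

\subsection{Nets and spanners}\label{sec:nets}
Har-Peled and Mendel~\cite{HM} construct each of the following, for a set $P$ of $n$ points in $M$, in expected time $O(n\log n)$.
\begin{enumerate}
\item[(N1)] A net-tree. It assigns to each point a level in $\Z\cup\{\infty\}$ such that the points of level at least $l$ are pairwise at least $11^{l-1}/4$ apart, and every point of $P$ is within $4\cdot 11^l$ of one of them.
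\item[(N2)] A $(1+\epsilon)$-spanner: a graph on $P$ with $O(n)$ edges in which any two points $x,y$ are joined by a path of length at most $(1+\epsilon)\dist(x,y)$.
\item[(N3)] A data structure which finds a $2$-approximate nearest neighbor in $P$ in time $O(\log n)$.
\item[(N4)] A well-separated pair decomposition with $O(n)$ pairs and any constant separation. If the points are pairwise at least $\rho$ apart, this lists all pairs at distance $O(\rho)$, since for a large enough separation they appear as pairs of singletons.
\end{enumerate}

\subsection{Computing ranks using Krylov sequences}
We need three facts about matrices over a field with $q$ elements.
\begin{enumerate}
\item[(K1)] Let $B$ be a square matrix of rank $r$, and let $U$ and $V$ be random upper and lower triangular Toeplitz matrices with unit diagonal. With probability at least $1-r(r+1)/q$, the leading principal minors of $UBV$ of orders $1,\dots,r$ are all nonzero~\cite[Theorem~2]{KaSa}.
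\item[(K2)] Let $C$ have order $gs$ and nonzero leading principal minors of orders $s,2s,\dots,gs$. Put $G=\Delta C\Delta$, where $\Delta=\diag(x_1I_s,\dots,x_gI_s)$, and let $u$ be the $gs\times s$ matrix made of $g$ copies of $I_s$. Then the determinant of $\mathcal K(G)=[u,Gu,\dots,G^{g-1}u]$ is a nonzero polynomial in $x_1,\dots,x_g$, and so is that of $\mathcal K(G^\top)$~\cite[Theorem~2.1, Corollary~2.2]{EGGSV}.
\item[(K3)] The rank of an $N\times N$ matrix which is an $s\times s$ array of Toeplitz blocks can be computed with an expected $\Ot(s^2N)$ field operations~\cite{Kaltofen}.
\end{enumerate}
They combine in the usual way.

\begin{lemma}\label{lem:krylov}
Let $B$ be an $N\times N$ matrix over $\F$ and let $s\leq N$. Suppose that $B$ can be multiplied by an $N\times s$ matrix over any extension of $\F$ with $\mu\geq Ns$ field operations. Then $\rank B$ can be computed, correctly with probability at least $2/3$, in expected time $\Ot(\mu N/s+s^2N)$.
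\end{lemma}
\begin{proof}
We may assume that $N$ is large. Work in an extension with $q=\Theta(N^3)$ elements, put $r=\rank B$, and assume that the event in (K1) occurs. We find $r$ by binary search, so we need to test whether $k\leq r$ for a given $k\leq N$.

Let $C$ be the leading $k\times k$ block of $UBV$, padded with an identity block to order $gs$, where $g=\lceil k/s\rceil$. With $G$ as in (K2), consider
\begin{equation*}
H=\bigl(u^\top G^{i+j+1}u\bigr)_{0\leq i,j<g}=\mathcal K(G^\top)^\top\, G\,\mathcal K(G).
\end{equation*}
If $k>r$, then $C$ is singular and so is $H$. If $k\leq r$, then all leading principal minors of $C$ are nonzero, and $\det H$ is a nonzero polynomial of degree $O(N^2)$ by (K2). For random $x_1,\dots,x_g$ it then vanishes with probability $O(1/N)$.

The blocks of $H$ are obtained from $2g-1=O(N/s)$ products of $G$ with a $gs\times s$ matrix. Each costs $\mu+\Ot(Ns)$, because multiplying by a Toeplitz matrix is a polynomial multiplication. Each product with $u^\top$ costs $O(Ns)$. After a permutation of rows and columns, the block Hankel matrix $H$ has the form required in (K3).
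\end{proof}

For a sparse matrix $\mu=O(Ns)$, and the first term is $N^2$ whatever $s$ is. The rest of the paper depends on making $N$ smaller without making $\mu/(Ns)$ much larger.

\section{Ranks of separable matrices}\label{sec:rank}
A row of a matrix \idf{meets} a set of columns if it has a nonzero entry in one of them. The following definition refers to a family of matrices, with the same constants for all of its members.

\begin{definition}\label{def:sep}
A matrix is \idf{$d$-separable} if every column has $O(1)$ nonzero entries, and there is a constant $\gamma>0$ such that every sufficiently large set $J$ of columns can be split, in expected time $\Ot(|J|)$, into two parts of size at most $(1-\gamma)|J|$ in such a way that the number $\sigma(J)$ of rows meeting both parts is $O(|J|^{1-1/d})$.
\end{definition}

In this section $A$ is a $d$-separable matrix over $\F$ with $m$ columns. Splitting recursively gives, in expected time $\Ot(m)$, a binary tree of sets of columns. It has depth $O(\log m)$, and its leaves have bounded size.

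\subsection{Eliminating interior rows}
A row which meets $J$ is \idf{interior} to $J$ if it meets no column outside $J$. The other rows which meet $J$ form the \idf{boundary} $\partial J$. Let $r(J)$ be the rank of the submatrix formed by $J$ and its interior rows. Let $W(J)\subseteq\F^{\partial J}$ consist of the vectors in the span of $J$ which vanish on the interior rows. Thus the span of $J$ has dimension $r(J)+\dim W(J)$.

\begin{lemma}\label{lem:elim}
Let $J$ be the disjoint union of $J_1,\dots,J_t$ and put $W=\sum_iW(J_i)$. Then the span of $J$ has dimension $\sum_ir(J_i)+\dim W$, and $W(J)$ consists of the vectors in $W$ which vanish on the interior rows of $J$.
\end{lemma}
\begin{proof}
Project the span of $J$ to the rows which are interior to some $J_i$. On these rows the matrix is block diagonal. Hence the image has dimension $\sum_ir(J_i)$ and the kernel is $W$. All of these rows are interior to $J$, so $W(J)\subseteq W$.
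\end{proof}

Let $J_1$ and $J_2$ be the children of $J$ in the tree. A boundary row of one child which does not meet the other child belongs to $\partial J$. Therefore
\begin{equation}\label{eq:boundary}
|\partial J_1|+|\partial J_2|\leq|\partial J|+2\sigma(J).
\end{equation}
Applying Lemma~\ref{lem:elim} all the way up the tree is a form of nested dissection.

\begin{proposition}\label{prop:nd}
For every $w>\omega$, the rank of $A$ can be computed in expected time $\Ot(m^{w(1-1/d)})$.
\end{proposition}
\begin{proof}
We compute $r(J)$ and a basis of $W(J)$ from the leaves upwards. By Lemma~\ref{lem:elim}, an internal node needs Gaussian elimination on a matrix of order at most $e(J)=|\partial J_1|+|\partial J_2|$, which takes time $O(e(J)^w)$~\cite{IMH}. Let $a_t$ be the $\ell^w$-norm of the numbers $|\partial J|$ over the nodes of depth $t$, and $e_t$ that of the numbers $e(J)$ over the internal nodes of depth $t$. The nodes of one depth are disjoint sets, and $w(1-1/d)\geq1$. So \eqref{eq:boundary} gives
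\begin{equation*}
a_{t+1}\leq e_t\leq a_t+O\Bigl(\bigl(\textstyle\sum_J|J|^{w(1-1/d)}\bigr)^{1/w}\Bigr)\leq a_t+O(m^{1-1/d}).
\end{equation*}
As $a_0=0$, we get $e_t=O(m^{1-1/d}\log m)$. The total cost of the eliminations is $O(\sum_te_t^w)$.
\end{proof}

For large $d$ the nodes near the root are too expensive, and we stop much earlier.

\begin{lemma}\label{lem:cells}
Let $b$ be a sufficiently large integer with $b\leq\sqrt m$. In expected time $\Ot(mb^2)$ one can compute an integer $r_0$ and two square matrices $E$ and $D$ of order $N=\Theta(mb^{-1/d})$ such that
\begin{equation*}
\rank A=r_0+\rank(ED).
\end{equation*}
Here $E$ has at most one nonzero entry in each column, and $D$ is block diagonal with $O(N/b)$ blocks of order $O(b)$.
\end{lemma}
\begin{proof}
Split only the sets with more than $b$ columns, and call the resulting leaves \idf{cells}. Summing \eqref{eq:boundary} over the internal nodes gives
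\begin{equation*}
\sum_{J\text{ a cell}}|\partial J|\leq 2\sum_{J\text{ internal}}\sigma(J)=O\Bigl(\sum_{\text{columns }j}\ \sum_{\text{internal }J\ni j}|J|^{-1/d}\Bigr)=O(mb^{-1/d}),
\end{equation*}
since the internal nodes containing a given column have sizes which exceed $b$ and grow geometrically.

A cell $J$ is met by $O(|J|)$ rows. In time $O(|J|^3)$ we compute $r(J)$ and a square matrix $D_J$ of order $|\partial J|$ whose columns span $W(J)$. Let $r_0=\sum_Jr(J)$ and $D=\diag(D_J)$. Each row of $D$ stands for a row of $A$; let $E$ add up the coordinates which stand for the same row. The columns of $ED$ span $\sum_JW(J)$, so the rank formula is Lemma~\ref{lem:elim}. Finally, pad both matrices with zeros to order $N$, and merge consecutive blocks of $D$ so that all but the last have order $\Theta(b)$.
\end{proof}

\subsection{Multiplying a small matrix by many vectors}
Lemma~\ref{lem:cells} lowers $N^2$ by a factor $b^{2/d}$. But the blocks are dense, so multiplying by a vector costs $b$ operations per coordinate, and this loss is far larger than the gain. The loss almost disappears when the same block is applied to enough vectors at once.

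Lotti and Romani~\cite{LR} showed that the exponent for multiplying a $b\times b$ matrix by a $b\times b^k$ matrix is $k+1+o(1)$ as $k\to\infty$. That is enough for some exponent below $2$ in each dimension. To get a saving which is polynomial in $1/d$ we need the rate in the next lemma. Its proof is a simple case of the laser method of Strassen and of Coppersmith and Winograd~\cite{Strassen,CW}. We include it to be self-contained; the recent rectangular bounds in~\cite{Uznanski,ABZ} may well give a better constant.

We use the standard properties of border rank: it is submultiplicative under tensor products, and unchanged when the three sets of variables of a trilinear form are permuted. We also use Bini's theorem~\cite{Bini,LR}. If the product of a $b\times b$ and a $b\times b^k$ matrix has border rank at most $b^\tau$ for one $b\geq2$, then for every $\tau'>\tau$ it can be computed with $O(b^{\tau'})$ operations for all $b$.

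\begin{lemma}\label{lem:batch}
Fix an integer $k\geq1$. Over any field, a $b\times b$ matrix can be multiplied by a $b\times b^{5k}$ matrix with $O(b^{5k+1+2.2/k})$ operations.
\end{lemma}
\begin{proof}
Consider the following bilinear maps in variables $x_0,x_1,x_2$ and $y_0,y_1,y_2$, where $a\in\{1,2\}$:
\begin{align*}
\mathsf T_1&:\quad z_0=x_0y_0, & z_a&=x_0y_a+x_ay_0,\\
\mathsf T_2&:\quad z_0=x_0y_0+x_1y_1+x_2y_2, & z_a&=x_0y_a.
\end{align*}
The first has border rank at most $3$, because $(x_0+tx_a)(y_0+ty_a)-x_0y_0=tz_a+O(t^2)$. The second is the same trilinear form with $y$ and $z$ exchanged. Let $h$ be a large integer, and put $L=3kh$ and $b=4^h$. Then $\mathsf T_1^{\otimes L}\otimes\mathsf T_2^{\otimes L}$ has border rank at most $9^L$.

The variables of this product are indexed by pairs of words in $\{0,1,2\}^L$. Group them into blocks $X_{S,S'}$, $Y_{Q,Q'}$ and $Z_{R,R'}$ according to the supports of the two words. The blocks $X_{S,S'}$ and $Y_{Q,Q'}$ contribute to $Z_{R,R'}$ exactly when
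\begin{equation}\label{eq:blocks}
R=S\sqcup Q\qquad\text{and}\qquad Q'=S'\sqcup R'.
\end{equation}
In that case the letters on $S$, $Q$ and $R'$ are copied to the output, and the letters on $S'$ are summed over. So the contribution is the product of $X_{S,S'}$, read as a $2^{|S|}\times2^{|S'|}$ matrix, with $Y_{Q,Q'}$, read as a $2^{|S'|}\times2^{|Q|+|R'|}$ matrix.

Keep only the blocks with
\begin{equation*}
|S|=|S'|=2h,\qquad |Q|=|R'|=2kh-h,\qquad |R|=|Q'|=2kh+h,
\end{equation*}
setting all other inputs to zero. Relation \eqref{eq:blocks} defines a bipartite graph between the $Y$-blocks and the $Z$-blocks, whose edges are labelled by $X$-blocks. Each side has $v=\binom L{2kh-h}\binom L{2kh+h}$ vertices. Every vertex has degree $g=\binom{kh+h}{2h}\binom{2kh+h}{2h}$, and the edges at a vertex have distinct labels.

Select each label independently with probability $1/(4g)$. Call an edge isolated if its label is selected and the label of no adjacent edge is. There are fewer than $2g$ adjacent edges, all with other labels, so this has probability at least $1/(8g)$. Hence some selection has at least $v/8$ isolated edges. Substitute one and the same $b\times b$ matrix $X$ for all selected blocks, and zero for the others. The $Z$-block of each isolated edge is then $X$ times the $Y$-block of that edge. These $Y$-blocks are distinct, and each has $2^{4kh}$ entries. So the product of a $b\times b$ and a $b\times s$ matrix has border rank at most $9^L$ for some $s$ with
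\begin{equation*}
\tfrac18\,v\,2^{4kh}\leq bs\leq 9^L.
\end{equation*}

Now $v2^{4kh}/9^L=\Pr[\xi=2kh-h]\cdot\Pr[\xi=2kh+h]$, where $\xi$ is binomial with parameters $L$ and $2/3$. Each factor is at least $e^{-LI}/(L+1)$, where $I$ is the relative entropy of $2/3\mp h/L$ with respect to $2/3$. Bounding $I$ by the $\chi^2$-divergence gives $I\leq\frac92(h/L)^2$. The product is thus at least $e^{-3h/k}/(L+1)^2$, and since $3/\ln4<2.17$,
\begin{equation*}
9^L\leq 8(L+1)^2\,b^{1+2.17/k}\,s.
\end{equation*}
Moreover $s\leq 729^{kh}\leq b^{5k}$. Cutting $b^{5k}$ columns into at most $2b^{5k}/s$ groups, we see that the product in the lemma has border rank at most $16(L+1)^2b^{5k+1+2.17/k}$. For large $h$ this is below $b^{5k+1+2.19/k}$, and Bini's theorem applies.
\end{proof}

\subsection{A subquadratic rank theorem}
\begin{theorem}\label{thm:rank}
The rank of a $d$-separable matrix over $\F$ with $m$ columns can be computed, correctly with probability at least $2/3$, in expected time $\Ot(m^{2-0.045/d^2})$.
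\end{theorem}
\begin{proof}
We may assume that $m$ is large. Put $b=\lceil m^{1/(20d)}\rceil$ and $s=b^{10d}=\Theta(\sqrt m)$. Apply Lemma~\ref{lem:cells}, which takes time $\Ot(m^{1+1/(10d)})$, and note that $s\leq N$. By Lemma~\ref{lem:batch} with $k=2d$, a block of $D$ can be applied to $s$ vectors with $O(sb^{1+1.1/d})$ operations. Thus $ED$ can be multiplied by an $N\times s$ matrix with $\mu=O(Nsb^{1.1/d})$ operations. Lemma~\ref{lem:krylov} finds the rank of $ED$ in time
\begin{equation*}
\Ot\bigl(N^2b^{1.1/d}+s^2N\bigr)=\Ot\bigl(m^2b^{-0.9/d}+m^2b^{-1/d}\bigr)=\Ot\bigl(m^{2-0.045/d^2}\bigr).\qedhere
\end{equation*}
\end{proof}

\section{Approximating persistence diagrams in fixed dimension}\label{sec:approx}
In this section we reduce the approximation of persistence diagrams to Theorem~\ref{thm:rank}. A persistent Betti number involves two scales which may be far apart, so we begin with a separator lemma that allows for two scales.

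\subsection{Local matrices}
\begin{definition}
A matrix is \idf{local} if its rows and columns are given positions in $M$, and its rows are given positive radii, such that:
\begin{enumerate}
\item each column has $O(1)$ nonzero entries, and $O(1)$ columns share any one position;
\item if a row of radius $h$ meets a column, then their positions are at distance at most $h$;
\item at most two radii occur, and a closed ball of radius $h$ contains $O(1)$ rows of radius $h$.
\end{enumerate}
\end{definition}
For example, the boundary matrices of a subcomplex of the cubical grid in $\R^d$ are local. The next lemma is a variant of the sphere separator theorem~\cite{MTTV}, and we follow Har-Peled's proof~\cite{HP,HM}.

\begin{lemma}\label{lem:local}
Local matrices are $d$-separable.
\end{lemma}
\begin{proof}
All balls in this proof are closed. Let $J$ be a set of $m$ columns, with $m$ large, and put $\gamma=1/(2\cdot8^dC_0)$. Let $R_*$ be the least radius of a ball which is centered at a column of $J$ and contains at least $\gamma m$ columns of $J$. By the first condition, $R_*>0$.

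Let $x$ be the position of a random column of $J$, and let $R$ be the least radius for which $B(x;R)$ contains at least $\gamma m$ columns of $J$. With probability at least $\gamma$ the point $x$ lies in the optimal ball, and then $R\leq2R_*$. In that case the columns in $B(x;2R)$ are covered by at most $8^dC_0$ balls of radius $R_*/2$ centered at columns of $J$, so there are at most $m/2$ of them. We repeat until $B(x;2R)$ contains at most $m/2$ columns of $J$.

Choose $R'$ uniformly in $[R,2R]$, and split $J$ into the columns inside and outside $B(x;R')$. Both parts have size at most $(1-\gamma)m$. A row with position $y$ and radius $h$ meets both parts only if $|\dist(x,y)-R'|\leq h$, which has probability at most $2h/R$. For each of the two radii we bound the expected number of such rows.
\begin{itemize}
\item If $h\leq Rm^{-1/d}$, it is $O(m^{1-1/d})$, as only $O(m)$ rows meet $J$.
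\item If $Rm^{-1/d}<h\leq R$, the rows in question lie in $B(x;3R)$. This ball is covered by $O((R/h)^d)$ balls of radius $h$, so the expectation is $O((R/h)^{d-1})=O(m^{1-1/d})$.
\item If $h>R$, they lie in $B(x;3h)$, and there are $O(1)$ of them.
\end{itemize}
By Markov's inequality an expected $O(1)$ trials give a good split. Each takes time $\Ot(m)$.
\end{proof}

\subsection{A sequence of complexes on nets}\label{sec:tower}
Let $P\subseteq M$ have $n$ points. Put $\lambda=\sqrt{1+\epsilon}$, $\eta=1-1/\lambda$ and $\alpha_i=\lambda^i$ for $i\in\Z$, so that $\alpha_i-\alpha_{i-1}=\eta\alpha_i$. Let $l$ be the largest integer with $4\cdot11^l\leq\eta\alpha_i/2$, and let $P_i$ consist of the points of level at least $l$ in (N1). Then $P_{i+1}\subseteq P_i$, and every point of $P$ is within $\eta\alpha_i/2$ of $P_i$. The points of $P_i$ are pairwise at least $\kappa\alpha_i$ apart, where $\kappa=\eta/4000$.

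Write $K_i=K(P_i;\alpha_i)$. For $j>i$, a map $P_i\to P_j$ which moves points by at most $\eta\alpha_j$ is a simplicial map $K_i\to K_j$. By Lemma~\ref{lem:functor} we get a persistence module $\mathbb V$ with $V(\alpha)=H_p(K_i)$ for $\alpha_i\leq\alpha<\alpha_{i+1}$.

\begin{proposition}\label{prop:tower}
The modules $\mathbb V$ and $H_p(K(P;-))$ are $(1+\epsilon)$-approximate.
\end{proposition}
\begin{proof}
If $\alpha_i\leq\alpha<\alpha_{i+1}$, then $(P_i,\alpha_i)\preceq(P,\alpha)\preceq(P_{i+2},\alpha_{i+2})$ and $V(\lambda^2\alpha)=H_p(K_{i+2})$. This provides the maps, and Lemma~\ref{lem:functor} the commutativity.
\end{proof}

Let $\beta^{i,j}$ be the rank of $H_p(K_i)\to H_p(K_j)$, for $i\leq j$. The multiplicity of the interval $[\alpha_i,\alpha_{j+1})$ in $\mathbb V$ is
\begin{equation}\label{eq:mult}
\beta^{i,j}-\beta^{i-1,j}-\beta^{i,j+1}+\beta^{i-1,j+1}.
\end{equation}

\subsection{Removing the dependence on the spread}
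There may be $n$ or more relevant scales, so we cannot afford a rank computation of size $n$ for each pair of them. The next two lemmas show that few pairs matter, and that their total size is nearly linear. In this subsection $p\geq1$. Put $T=1+\lceil\log_\lambda 2n\rceil$.

\begin{lemma}\label{lem:short}
If $j\geq i+T$, then $\beta^{i,j}=0$.
\end{lemma}
\begin{proof}
The vertex set of a component of $K_i$ has diameter less than $2n\alpha_i\leq\alpha_{j-1}$. Its image in $P_j$ therefore lies in an open ball of radius $\alpha_{j-1}+\eta\alpha_j=\alpha_j$. So each component is mapped into a single simplex.
\end{proof}

Fix a minimum spanning tree of the spanner in (N2). The \idf{$t$-clusters} are the components of the forest formed by its edges of length at most $t$. They are also the components formed by the spanner edges of length at most $t$. Hence a $t$-cluster has diameter less than $nt$, and points in different $t$-clusters are more than $t/2$ apart.

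Put $t_i=\kappa\alpha_i/n$ and $\tau_i=4\alpha_{i+T}$. Let $E_i$ be the set of tree edges with length in $(t_i,\tau_i]$. Let $Z_i$ be the union of the $\tau_i$-clusters which contain an edge of $E_i$, and put $n_i=|P_i\cap Z_i|$.

\begin{lemma}\label{lem:window}
For $i\leq j\leq i+T$, the number $\beta^{i,j}$ is the rank of
\begin{equation}\label{eq:window}
H_p\bigl(K(P_i\cap Z_i;\alpha_i)\bigr)\to H_p\bigl(K(P_j\cap Z_i;\alpha_j)\bigr).
\end{equation}
Moreover $\sum_in_i=O(n\log n)$, and all nonempty sets $P_i\cap Z_i$ can be listed in time $\Ot(n)$.
\end{lemma}
\begin{proof}
Different $\tau_i$-clusters are more than $2\alpha_j$ apart. So $K_i$, $K_j$ and the map between them split as disjoint unions over the $\tau_i$-clusters. A $t_i$-cluster has diameter less than $\kappa\alpha_i$ and contains at most one point of $P_i$. A $\tau_i$-cluster outside $Z_i$ is a single $t_i$-cluster, and contributes nothing to $H_p(K_i)$. This proves the first claim.

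Every $t_i$-cluster in $Z_i$ contains an endpoint of an edge of $E_i$, so $n_i\leq2|E_i|$. Since $\tau_i/t_i=O(n^2)$, each of the $n-1$ tree edges lies in $O(\log n)$ of the sets $E_i$, and these indices can be read off from its length. Run through the indices with $E_i\neq\emptyset$ in increasing order, and maintain the $t_i$-clusters in a union-find structure which stores a point of highest level in each cluster. This is the only point of the cluster that can lie in $P_i$. So two queries for each edge of $E_i$ produce $P_i\cap Z_i$.
\end{proof}

\begin{lemma}\label{lem:matrices}
For $i\leq j\leq i+T$, one can construct in expected time $\Ot(n_i)$ three local matrices with $O(n_i)$ columns whose ranks determine $\beta^{i,j}$.
\end{lemma}
\begin{proof}
Let $K$ and $K'$ be the $(p+1)$-skeleta of the two complexes in \eqref{eq:window}. Their vertices are at least $\kappa\alpha_i$ and $\kappa\alpha_j$ apart, respectively, so each vertex lies in $O(1)$ simplices. We get the vertices of $K'$ from those of $K$ by looking at levels, the edges from (N4), and the remaining simplices by $O(1)$ tests at each vertex. If $j>i$, then (N3) gives a vertex map $K\to K'$ which moves points by at most $\eta\alpha_j$. If $j=i$, we take the identity. Let $f\colon C_p(K)\to C_p(K')$ be the induced map, let $\partial$ and $\partial'$ be the boundary maps on $C_p(K)$ and $C_{p+1}(K')$, and put
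\begin{equation*}
A=\begin{pmatrix}\partial&0\\ f&\partial'\end{pmatrix}.
\end{equation*}
Projecting the image of $A$ to the first block of rows has image $\operatorname{im}\partial$ and kernel $f(\ker\partial)+\operatorname{im}\partial'$. Therefore
\begin{equation*}
\beta^{i,j}=\rank A-\rank\partial-\rank\partial'.
\end{equation*}
Place each simplex at one of its vertices. Give the rows from $K$ radius $3\alpha_i$, and those from $K'$ radius $3\alpha_j$. The second condition of locality is then the triangle inequality. The other two hold because the vertices are separated and each lies in $O(1)$ simplices.
\end{proof}

\subsection{The approximation algorithm}
\begin{theorem}\label{thm:main}
Fix $d\geq2$, $\epsilon>0$, $p\geq0$ and a finite field $\F$. Given $n$ points in $\R^d$, a $(1+\epsilon)$-approximation of their \Cech{} persistence diagram in degree $p$ can be computed, correctly with probability at least $1-1/n$, in expected time
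\begin{equation*}
O\bigl(n^{2-1/(25d^2)}\bigr).
\end{equation*}
It can also be computed in expected time $O(n^{w(1-1/d)})$ for every $w>\omega$. Both bounds hold for the Vietoris--Rips diagram of $n$ points in any metric space of dimension at most $d$.
\end{theorem}
\begin{proof}
Let $p=0$. The spanner edges of length less than $2\alpha$ form a subgraph of $K(P;\alpha)$, and the endpoints of any edge of $K(P;\alpha)$ are joined by spanner edges of length less than $2(1+\epsilon)\alpha$. The two modules of components are thus $(1+\epsilon)$-approximate. We output $(0,\infty)$, and an interval $(0,\ell/2]$ for each edge of length $\ell$ in the spanning tree. This takes time $\Ot(n)$.

Let $p\geq1$. By Proposition~\ref{prop:tower} it suffices to find the intervals of $\mathbb V$. By Lemmas~\ref{lem:short} and~\ref{lem:window} we have $\beta^{i,j}=0$ unless $n_i>0$ and $j<i+T$. In particular, all intervals have the form $[\alpha_i,\alpha_{j+1})$ for such a pair $(i,j)$. For each of these pairs we build the matrices of Lemma~\ref{lem:matrices}, which are $d$-separable by Lemma~\ref{lem:local}. We compute their ranks by Theorem~\ref{thm:rank}, taking the majority of $O(\log n)$ runs, or by Proposition~\ref{prop:nd}. There are $O(n\log^2n)$ ranks, so all are correct with probability at least $1-1/n$. Formula \eqref{eq:mult} then gives the diagram.

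Let $\theta\geq1$ be the exponent of the rank algorithm. Since $n_i\leq n$, the total time is, up to logarithmic factors,
\begin{equation*}
n+T\sum_in_i^\theta\leq n+Tn^{\theta-1}\sum_in_i=\Ot(n^\theta).
\end{equation*}
The logarithms are absorbed in the first bound because $0.045>1/25$, and in the second by using a slightly smaller $w$.
\end{proof}

\section{Computational hardness}\label{sec:hard}
In this section $d\geq3$ and $\F=\Z_2$. We first lay out an arbitrary sparse matrix on a grid, and then realize it as a matrix of linking numbers.

\subsection{Laying out a matrix on a grid}
A matrix is \idf{$\ell$-gridded} if its rows and columns are placed at points of $\{1,\dots,\ell\}^d$, with $O(1)$ of them at each point, and nonzero entries occur only between equal or adjacent points.

\begin{lemma}\label{lem:grid}
Let $A$ have $m$ nonzero entries and no zero column. For some $\ell=O(m^{1/(d-1)})$, one can construct in time $O(\ell^d)$ an $\ell$-gridded matrix $A'$ with $\dim\ker A'=\dim\ker A$.
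\end{lemma}
\begin{proof}
Let $a$ be the least power of two with $a^{d-1}\geq m$, and fix a Hamiltonian path in the grid $\Gamma=\{1,\dots,a\}^{d-1}$. List the nonzero entries along this path column by column; this gives each entry a source. Listing them row by row gives each a target. Extend the map from sources to targets to a permutation of $\Gamma$.

We route this permutation by the classical method of Bene\v s~\cite{Benes}. For each point, join the line through it in the last coordinate direction to the corresponding line through its image. This gives an $a$-regular bipartite multigraph, whose edges we color properly with $a$ colors by repeated halving along Euler tours. Move each point within its line to the layer given by its color, then within that layer to the line of its image, and then within that line. By induction on the dimension, applied in all layers at once, the permutation is a product of $2d-3$ permutations that each change only one fixed coordinate. This takes time $\Ot(m)$.

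Realize each factor in a slab $\Gamma\times\{0,\dots,a+1\}$. A point whose coordinate changes from $x$ to $x'$ rises to height $x$, moves horizontally to $x'$, and rises to the top. At most three such paths pass through any vertex. Stacking the slabs, we join the source of each entry in the bottom layer to its target in the top layer, with $O(1)$ paths through each vertex.

Now take an unknown for each entry $e$ and each vertex on its path, and require consecutive unknowns to be equal. Call their common value $x_e$. In the bottom layer, require $x_e=x_{e'}$ for consecutive entries of a column. In the top layer, add an unknown $y_e$ and the equation $y_e=x_e+y_{e^-}$, where $e^-$ is the previous entry of the same row; the last term is omitted if there is none. Require $y_e=0$ for the last entry of each row. The solutions of this system correspond bijectively to the elements of $\ker A$, and its matrix $A'$ is gridded.
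\end{proof}

\subsection{From a gridded matrix to a point cloud}
\begin{lemma}\label{lem:cloud}
Fix $c\geq1$. There are constants $0<\alpha_*<\beta_*$ with the following property. From an $\ell$-gridded matrix $A'$ one can construct, in time $O(\ell^d)$, a set $P\subseteq\R^d$ such that $V(\alpha_*)\to V(\beta_*)$ has the same rank as $A'$ whenever $\mathbb V$ and the \Cech{} module of $P$ in degree $1$ are $c$-approximate.
\end{lemma}
\begin{proof}
Replace each grid point by a cubical block of unit cubes, whose side is a large constant. For each row, place a \idf{ring} in its block: a $3\times\dots\times3\times1$ box of unit cubes with the central cube left out. Keep the rings at distance at least $3$ from each other and from the boundaries of the blocks. Let $Y$ be the union of all remaining closed unit cubes. The complement of $Y$ in the sphere $\R^d\cup\{\infty\}$ consists of an open ball and the interiors of the rings, each homotopy equivalent to $S^{d-2}$. By Alexander duality, $H_1(Y)$ has a basis with one element for each row, namely a small loop linking its ring.

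A column of $A'$ is thus an element of $H_1(Y)$. It involves $O(1)$ rings, all in its own block or adjacent ones. Represent it by a closed walk through centers of face-adjacent cubes of $Y$, which starts in its block and has bounded length, at least four. Each cube is visited $O(1)$ times in total.

We move the vertices of these walks, one at a time, by less than $1/10$ to points of a fixed fine lattice. Each time we avoid the affine hulls of all sets of at most three earlier vertices within distance $5$. There are $O(1)$ such subspaces, of dimension at most $2<d$, so a small constant lattice spacing suffices. The homology classes do not change, since two face-adjacent cubes form a convex set. The walks are now disjoint simple closed polygons in $Y$. Let $X$ be their union. Then
\begin{equation}\label{eq:link}
H_1(X)\to H_1(Y)\quad\text{has matrix }A'.
\end{equation}
Up to translation there are finitely many possibilities for two nearby segments. So segments without a common vertex are at distance at least $\rho$, for a constant $\rho>0$. For $\alpha\leq\rho/2$ the open $\alpha$-neighborhoods of the segments have the same nerve as the segments themselves. By the Nerve lemma, the inclusion of $X$ in its open $\alpha$-neighborhood $X_\alpha$ is then a homotopy equivalence.

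Choose $\xi\leq\min\{\rho,1/(4dc^2)\}$ with $1/\xi$ an integer, and put $\zeta=\xi/(2c^2)$. Let $P'\subseteq X$ consist of $O(1)$ points on each segment, such that every point of $X$ is at distance less than $\zeta$ from $P'$. Let $P$ consist of $P'$ and the points of $Y\cap\xi\Z^d$ at distance at least $\xi$ from $X$. Every point of $Y$ is at distance less than $(\sqrt d/2+1)\xi+\zeta<d\xi$ from $P$. The whole construction takes constant time per block.

Write $U(Q;\alpha)$ for the union of the open balls of radius $\alpha$ around the points of $Q$. By the Nerve lemma the \Cech{} module of $P$ is $H_1(U(P;-))$. Suppose that
\begin{equation}\label{eq:range}
\zeta\leq\alpha\leq\xi/2\qquad\text{and}\qquad d\xi\leq\beta\leq1/4.
\end{equation}
Then $U(P;\alpha)$ is the disjoint union of $U(P';\alpha)$ and of single balls, and
\begin{equation*}
X\subseteq U(P';\alpha)\subseteq X_\alpha\subseteq U(P;\beta).
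\end{equation*}
So $H_1(U(P;\alpha))$ and $H_1(X)$ have the same image in $H_1(U(P;\beta))$. Next, $U(P;\beta)$ contains $Y$ and lies in its $1/4$-neighborhood, which retracts onto $Y$ because $Y$ is a union of lattice cubes. So $H_1(Y)\to H_1(U(P;\beta))$ is injective. By \eqref{eq:link}, the map of the \Cech{} module from $\alpha$ to $\beta$ has rank equal to $\rank A'$ throughout the range \eqref{eq:range}.

Put $\alpha_*=c\zeta$ and $\beta_*=1/(4c)$. The rank of $V(\alpha_*)\to V(\beta_*)$ is at least that of the \Cech{} map from $\alpha_*/c$ to $c\beta_*$, and at most that of the \Cech{} map from $c\alpha_*$ to $\beta_*/c$. Both pairs satisfy \eqref{eq:range}.
\end{proof}

\begin{theorem}\label{thm:hard}
Fix $d\geq3$, $c\geq1$ and $\theta\geq1$. Suppose that a $c$-approximation of the \Cech{} or Vietoris--Rips diagram in degree $1$ of $n$ points in $\R^d$ can be computed in time $O(n^\theta)$. Then the rank of a matrix over $\Z_2$ with $m$ nonzero entries can be computed in time $O(m^{\theta d/(d-1)})$. This is truly subquadratic if $\theta<2-2/d$.
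\end{theorem}
\begin{proof}
The \Cech{} and Vietoris--Rips modules are $2$-approximate, so after doubling $c$ we may assume that the algorithm is for the former. Delete the zero columns and apply Lemmas~\ref{lem:grid} and~\ref{lem:cloud}. The resulting point cloud has $O(m^{d/(d-1)})$ points. The number of output intervals which contain $[\alpha_*,\beta_*]$ is $\rank A'$. This determines $\dim\ker A'=\dim\ker A$, and hence $\rank A$.
\end{proof}

\section{Conclusions and future work}
We have shown that the persistence diagram of a point cloud of fixed dimension can be approximated to any fixed relative accuracy in truly subquadratic time. We have also shown that the saving in the exponent is of order at most $1/d$, unless the quadratic bound for sparse rank can be beaten in general.

The main open question is whether the right saving is of order $1/d$ or $1/d^2$. In our algorithm one factor $1/d$ comes from the isoperimetry of the cells. The other comes from their size: the block $b$ must be applied to $b^{\Theta(d)}$ vectors at once, which limits $b$ to $n^{O(1/d)}$. Larger cells would seem to require a way of solving many sparse systems with the same matrix that does not pass through dense blocks. Already in $\R^3$ there is a gap between the exponents $4/3$ and $3/2$.

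It would also be interesting to know whether the first bound of Theorem~\ref{thm:main} can be reached deterministically, and whether partial elimination followed by block iteration is useful at realistic input sizes.

\end{document}
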